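\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{deff}{Definition}
\newtheorem{propos}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corol}{Corollary}
\newcommand{\proof}{{\bf Proof.}~}
\newcommand{\head}[1]{\vskip 4mm\begin{center}\large\bf #1\end{center}\vskip 2mm}

\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\cal O}}
\newcommand{\E}{{\cal E}}
\newcommand{\K}{{\cal K}}
\newcommand{\W}{{\cal W}}
\newcommand{\Y}{{\cal Y}}
\newcommand{\G}{{\cal G}}
\newcommand{\HH}{{\cal H}}
\newcommand{\LL}{{\cal L}}
\newcommand{\sll}{{\mathfrak{sl}}}
\newcommand{\IC}{{\rm IC}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\End}{{\rm End}}
\newcommand{\pr}{\partial}
\newcommand{\bs}{\bar\sigma}

\begin{document}

\begin{center}
{\bf\large Decomposition Theorem for Hyperholomorphic Bundles and\\
the Nahm Transform in Higher Dimensions.}
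\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 8mm

The cohomology groups of the members of a family seldom form a vector
bundle over the base, because their dimensions jump. For a proper map of
smooth algebraic varieties the jumps are governed by the decomposition
theorem of Beilinson, Bernstein, Deligne and Gabber \cite{BBD}. The direct
image of the constant sheaf is a sum of shifted intersection complexes, so
it can be rebuilt from local systems on the strata. Families of holomorphic
bundles obey no such law. Already for bundles on $\PP^1$ a jump can produce
torsion of any length.

Hyperholomorphic bundles are much closer to the topological situation.
Verbitsky \cite{V1} proved that their cohomology satisfies the hard
Lefschetz theorem, with the K\"ahler class replaced by the conjugate $\bs$
of the holomorphic symplectic form. Gerasimov and Kotov \cite{GK} used the
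same quaternionic symmetry to refine the families index theorem by a
transgression of order four. Their formula, like the hyperk\"ahler Fourier
transform of \cite{BBH}, is written in terms of the bundle of kernels of
the Dirac operators, and so concerns families without jumps. For general
families Verbitsky studied the reflexive hulls of the direct image sheaves
(see \cite{V3}), which forget the torsion and the way the sheaves are glued
into a complex.

In this paper we determine the whole direct image and show that it
satisfies a decomposition theorem. Let $M$ be a compact hyperk\"ahler
manifold of complex dimension $2n$, let $B$ be any hyperk\"ahler manifold,
and let $E$ be a hyperholomorphic bundle on $M\times B$. Then $B$ is
canonically stratified by hyperk\"ahler submanifolds $B_c$ of complex
codimension $2c$, and
$$
R\pi_*E\;\simeq\;\bigoplus_{c,k}\IC(W_{c,k})[-n-k],\qquad
W_{c,-k}\simeq W_{c,k}.
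$$
Here $W_{c,k}$ is an explicit hyperholomorphic bundle on $B_c$, and $\IC$
is Deligne's intersection complex, formed with $\OO$-modules in place of
local systems. For compact $B$ the summands split further into simple ones.
It follows that the torsion of each $R^q\pi_*E$ splits off and that the
quotient is reflexive. It also follows that the Nahm transform exists on
hyperk\"ahler tori of every dimension without any vanishing hypothesis, and
takes an irreducible bundle to a single intersection complex. This gives a
generic vanishing theorem and the inequality $(-1)^n ch_{2n}\ge 0$, with a
description of the case of equality.

Intersection complexes of coherent sheaves were introduced by Deligne and
by Arinkin and Bezrukavnikov \cite{AB}. The closest precedent for our
result is the theorem of Schnell \cite{Sn} that the Fourier--Mukai transform
of a simple holonomic $D$-module on an abelian variety is such a complex.
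He suggested that there should be a theory of ``hyperk\"ahler perverse
sheaves'', and the summands above may be viewed as its objects of geometric
origin. We do not attempt an intrinsic characterization of these objects.
The proof borrows several ideas from Hodge theory: twistor weights
\cite{Si}, the linearity of jump loci \cite{GL,BW,V4}, degenerations of
polarizations \cite{CKS}, and the splitting criteria of \cite{D,CM}. Its
algebraic core is an odd counterpart of results on commuting Lefschetz
operators found in \cite{CKS,CM,AHL}.

The text has two parts. The first is linear algebra. It describes the
modules over the exterior algebra of a quaternionic vector space that carry
a compatible Lefschetz operator. In the second part we show that these
modules are exact local models of the direct image, prove the
decomposition theorem and apply it to the Nahm transform. A lemma on limits
of metrics and the required facts on perverse sheaves are collected in the
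appendices.

\head{Generalization of the Lefschetz decomposition\\
for quaternionic exterior algebras}

Two elementary situations show what to expect. Let $H=\oplus H^i$ be a
graded Hermitian space and let $h$ act as $i$ on $H^i$. An operator $L$ of
degree $2$ with $[L,L^*]=h$ makes $H$ a representation of $\sll_2$, so that
$L^i:H^{-i}\to H^i$ is an isomorphism. Here $L$ is an independent piece of
data. On the other hand, place $\Lambda^*\C^2$ in degrees $-1,0,1$ and let
$b_1,b_2$ be the creation operators. Then $L=b_1b_2$ has the same property,
but now it is built from odd operators. We shall see that, after passing to
a graded space, the general Lefschetz operator is a sum of two commuting
operators of these two kinds.

Let $V$ be a complex vector space of dimension $2m$ with an antilinear map
$j$ such that $j^2=-1$. By a {\it module} we mean a finite dimensional
graded space $H$ with anticommuting operators $a_v$ of degree $1$, which
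depend linearly on $v\in V$. We fix a basis $e_1,\dots,e_{2m}$ with
$e_{m+r}=je_r$ for $r\le m$ and put
$$
a_\alpha=a_{e_\alpha},\qquad N=\sum_{r=1}^m a_r\,a_{m+r}.
$$
The operator $N$ commutes with all $a_v$. The shifted module $H[k]$ has
$H[k]^i=H^{i+k}$.

\begin{deff}
A polarization of a module $H$ is a Hermitian metric, for which the $H^i$
are mutually orthogonal, together with an operator $L$ of degree $2$ such
that
\begin{equation}\label{pol}
[L,L^*]=h,\qquad [L,a_v]=0,\qquad [L^*,a_v]=a_{jv}^* .
\end{equation}
The module is called balanced if it has a polarization with $L=N$.
\end{deff}

The second example above is balanced, with $a_v=b_1$ and $a_{jv}=b_2$. For
any polarized module, commuting $L^*$ with the identities $a_v^2=0$ and
$\{a_v,a_{jv}\}=0$ gives equations of ADHM type \cite{ADHM}:
\begin{equation}\label{adhm}
\{a_v,a_{jv}^*\}=0,\qquad
\Delta_v:=\{a_v,a_v^*\}=\{a_{jv},a_{jv}^*\}.
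\end{equation}
Hence $\Delta_v$ commutes with $a_v$, $a_{jv}$ and their adjoints. Since
$[L,a_v^*]=-a_{jv}$, it also commutes with $L$ and $L^*$.

\begin{propos}\label{flow}
Let $H$ be polarized. For $t\ge0$ there is a metric $\langle\,,\rangle_t$,
depending rationally on $t$, which forms a polarization together with
$L+tN$. It satisfies
\begin{equation}\label{var}
\|a_\alpha\|_t^2\le \frac1t,\qquad
\frac{d}{dt}\langle x,y\rangle_t=
-\frac12\sum_{\alpha}\langle[a_\alpha,a_\alpha^*]x,y\rangle_t ,
\end{equation}
where the operator norms and the adjoints refer to $\langle\,,\rangle_t$.
\end{propos}
\proof
The operator $L^*$ is the only solution of degree $-2$ of $[L,\cdot\,]=h$.
So the Weyl element $w=e^Le^{-L^*}e^L$ is a rational function of $L$ alone.
Put $S(x,y)=\langle wx,y\rangle$. The metric is determined by $S$ and $L$.
By the first two relations in (\ref{pol}), $a_v$ is a highest vector of
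weight $1$ for the adjoint action of $\sll_2$, and therefore
$[L^*,a_v]=-wa_vw^{-1}$. Given these two relations, the third one is
equivalent to
\begin{equation}\label{S}
S(a_vx,y)=-S(x,a_{jv}y).
\end{equation}

We first add to $L$ a single term $\tau a_va_{jv}$ with $\tau\ge0$.
Consider an eigenspace of $\Delta_v$ with eigenvalue $\lambda>0$. By
(\ref{adhm}), $b_1=a_v/\sqrt\lambda$ and $b_2=a_{jv}/\sqrt\lambda$ satisfy
the canonical anticommutation relations there. Put
$$
L_0=b_1b_2,\qquad h_0=[L_0,L_0^*]=\tfrac12([b_1,b_1^*]+[b_2,b_2^*]).
$$
By (\ref{pol}), $L-L_0$ commutes with $b_1,b_2,b_1^*,b_2^*$. Hence
$[h_0,L]=2L_0$ and $wh_0w^{-1}=-h_0$. On the kernel of $\Delta_v$ we have
$a_v=a_{jv}=0$, and we put $h_0=0$. The positive operator
$g=(1+\tau\Delta_v)^{h_0/2}$ then satisfies
$$
gLg^{-1}=L+\tau a_va_{jv},\qquad wgw^{-1}=g^{-1}.
$$
Take $\langle g^{-1}x,g^{-1}y\rangle$ as the new metric. The first two
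relations in (\ref{pol}) hold for this metric and $gLg^{-1}$. The new form
$S$ is $\langle g^{-1}wg^{-1}x,y\rangle=\langle wx,y\rangle$, which is the
old one. So (\ref{S}) still holds for all vectors of $V$, and we have a new
polarization. Each eigenvalue $\lambda$ of $\Delta_v$ is replaced by
$\lambda/(1+\tau\lambda)$, so the new norms of $a_v$ and $a_{jv}$ are at
most $\tau^{-1/2}$. The derivative of the metric at $\tau=0$ is
$-\langle\Delta_vh_0x,y\rangle$, and
$\Delta_vh_0=\frac12([a_v,a_v^*]+[a_{jv},a_{jv}^*])$.

Now perform this step for $v=e_1,\dots,e_m$ with parameters
$t_1,\dots,t_m$. The final metric is determined by $S$ and by
$L+\sum t_ra_ra_{m+r}$. It is therefore rational in the $t_r$ and
independent of the order of the steps. Performing the $r$-th step last
bounds $a_r$ and $a_{m+r}$, and gives the derivative with respect to $t_r$.
Setting all $t_r=t$ we get (\ref{var}). $\blacksquare$

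\begin{theorem}\label{th1}
A polarized module $H$ has a finite increasing filtration by graded
submodules $F_k$, with quotients $\Gr_k=F_k/F_{k-1}$, such that:

(i) $LF_k\subset F_{k+2}$, and $L^k:\Gr_{-k}\to\Gr_k$ is an isomorphism for
$k\ge0$;

(ii) the modules $\Gr_k[k]$ are balanced;

(iii) the filtration splits by graded submodules.
\end{theorem}
\proof
We let $t\to\infty$ in Proposition \ref{flow}. Put $s=1/t$ and
$(x,y)_s=t^i\langle x,y\rangle_t$ for $x,y\in H^i$. This rescaling
multiplies the adjoint of an operator of degree $d$ by $t^d$. So
$(\,,)_s$ and $L_s=N+sL$ form a polarization with $\|a_\alpha\|\le1$, and
\begin{equation}\label{Y}
s\pr_s(x,y)_s=-(Yx,y)_s,\qquad Y=h-X,\qquad
X=\frac12\sum_\alpha[a_\alpha,a_\alpha^*]=[N,L_s^*].
\end{equation}
The last equality follows from (\ref{pol}) and (\ref{adhm}). The norm of
$L_s$ depends only on the dimensions of the $H^i$. Thus $N$, $sL$ and $Y$
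stay bounded as $s\to0$.

We apply Lemma \ref{lim} of Appendix A to the filtration
$$
F_k=\{x\in H:\ (x,x)_s=O(s^{-k})\}.
$$
It shows that $a_vF_k\subset F_k$ and $LF_k\subset F_{k+2}$. It also gives
a limit metric on $\Gr=\oplus\Gr_k$, which forms a polarization together
with $N+\bar L$. Here $\bar L:\Gr_k\to\Gr_{k+2}$ is induced by $L$.

Let $|\cdot|$ denote the Hilbert--Schmidt norm. From (\ref{Y}),
$[h,L]=2L$ and $[a_\alpha,L]=0$ we obtain
$$
s\pr_s|sL|^2=2|sL|^2-([Y,sL],sL)=([X,sL],sL)
=\frac12\sum_\alpha|[a_\alpha^*,sL]|^2 .
$$
The function $|sL|^2$ is rational and bounded, so the left hand side tends
to zero. Hence $\bar L$ and $\bar L^*$ commute with all $a_v$ and $a_v^*$
on $\Gr$, and so with $N$ and $N^*$. Consequently
$$
h=h_1+h_2,\qquad h_1=[N,N^*],\qquad h_2=[\bar L,\bar L^*].
$$
The triples $(N,h_1,N^*)$ and $(\bar L,h_2,\bar L^*)$ generate commuting
actions of $\sll_2$, and the limit of $Y$ is $h_2$.

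Let $\Gamma$ act as $k$ on $\Gr_k$. By Lemma \ref{lim}, $\Gamma-h_2$ is
skew-Hermitian. It commutes with $\bar L$, because
$[\Gamma,\bar L]=2\bar L=[h_2,\bar L]$. Hence it commutes with $\bar L^*$
and with $h_2$. So $\Gamma$ is a normal operator with real eigenvalues, and
$\Gamma=h_2$. This proves (i). The spaces $\Gr_k$ are now seen to be
mutually orthogonal, and on $\Gr_k$ we have $[N,N^*]=h-k$ and
$[N^*,a_v]=a_{jv}^*$. This proves (ii).

Statement (iii) follows from (i) by Deligne's argument. Let $r$ be maximal
with $\Gr_{-r}\ne0$, and suppose $r>0$. Let $q:H\to\Gr_r$ be the
projection. The restriction of $qL^r$ to $F_{-r}$ is an isomorphism, and
$qF_{-r}=0$. Therefore
$$
H=F_{-r}\oplus H'\oplus L^rF_{-r},\qquad H'=\ker q\cap\ker qL^r .
$$
This is a decomposition into submodules compatible with the filtration. The
component $H'\to H'$ of $L$ commutes with the $a_v$ and again satisfies
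(i). We conclude by induction on $r$. $\blacksquare$

\medskip
A module $H$ defines a complex of free $\OO_V$-modules
$K(H)=(H\otimes\OO_V,\,a_z)$, whose differential at the point $z\in V$ is
$a_z$. The cohomology $H(z)$ of the operator $a_z$ is again a module. For
balanced modules its degrees are severely restricted.

\begin{propos}\label{amp}
Let $G$ be balanced and let $z\in V$. Suppose that a subspace
$V^0\subset V$ of codimension $2c$ acts by zero on $G(z)$. Then $G(z)^i=0$
for $|i|>c$, and there is a decomposition of modules
$$
G(z)\simeq\big(\Lambda^*(V/V^0)\otimes G(z)^{-c}\big)\oplus G',
$$
where $G'$ lies in degrees $|i|<c$.
\end{propos}
\proof
The space $G(z)\simeq\ker\Delta_z$ is preserved by $N$ and $N^*$. Hence
$N^i:G(z)^{-i}\to G(z)^i$ is an isomorphism for $i\ge 0$. But $N$ acts on
$G(z)$ as an element of $\Lambda^2(V/V^0)$, so $N^{c+1}=0$. This gives the
vanishing, and shows that
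$\Lambda^{2c}(V/V^0)\otimes G(z)^{-c}\to G(z)^c$ is an isomorphism.
Therefore the composition of the natural module maps
$$
\Lambda^*(V/V^0)\otimes G(z)^{-c}\to G(z)\to
{\rm Hom}(\Lambda^*(V/V^0),G(z)^c)
$$
is an isomorphism. Take for $G'$ the kernel of the second map.
$\blacksquare$

\head{Intersection complexes of hyperholomorphic bundles}

Let $M$ be a compact hyperk\"ahler manifold of complex dimension $2n$, and
let $B$ be a hyperk\"ahler manifold of complex dimension $2m$, not
necessarily compact. Let $E$ be a {\it hyperholomorphic} bundle on
$M\times B$. This means a Hermitian bundle with a unitary connection whose
curvature $\Theta$ is invariant under the group $SU(2)$ of unit
quaternions. Equivalently, $\Theta$ has type $(1,1)$ for each induced
complex structure $\zeta\in\PP^1$. We write $E_b$ for the restriction of
$E$ to $M\times\{b\}$, and $\pi$ for the projection to $B$.

All the complex structures will be treated at once on the twistor space
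$p:Z(B)=B\times\PP^1\to\PP^1$. Its horizontal lines $s_b=\{b\}\times\PP^1$
are holomorphic, with normal bundle $\OO(1)^{2m}$ \cite{HKLR}. The pull-back
$\E$ of $E$ to $Z(M\times B)=Z(M)\times_{\PP^1}Z(B)$ is holomorphic. By
Grauert's theorem
$$
\K=R\pi_*\E\,(-n)[n]
$$
is a perfect complex on $Z(B)$, that is, locally a bounded complex of free
modules of finite rank, and its formation commutes with base change. By the
{\it fibre} of a perfect complex at a point we mean the cohomology of its
derived restriction to that point. The fibre of $\K$ at $(b,\zeta)$ is the
graded space $H_b$ with $H_b^i=H^{n+i}(M,E_b)$.

We need two results of Verbitsky. Write
$T^*M\otimes\C=\Xi_M\otimes\C^2$, with $SU(2)$ acting on the second factor.
The $(0,1)$-forms for the structure $\zeta$ are then
$\Xi_M\otimes\OO(1)_\zeta$. The Dolbeault operator for $\zeta$ becomes
$\bar\pr+\zeta\bar\pr_J$, and the Laplacians of all these operators are
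proportional. So the space of harmonic sections of
$\Lambda^q\Xi_M\otimes E_b$ does not depend on $\zeta$. This gives the
first result \cite[Proposition 6.3]{V2}: for a hyperholomorphic bundle on a
compact hyperk\"ahler manifold,
\begin{equation}\label{pure}
R^qp_*\E_b=H^q(M,E_b)\otimes\OO(q).
\end{equation}
The second result is that multiplication by $\bs$ and its adjoint preserve
the harmonic forms \cite[Theorems 4.2 and 4.2.A]{V1}.

By (\ref{pure}) for the trivial bundle, $\bs$ defines a nowhere vanishing
section of $R^2p_*\OO(-2)$. Since $\PP^1$ is a curve, this section lifts to
$H^2(Z(M),\OO(-2))$. We obtain a morphism
$$
L:\K\to\K(-2)[2],
$$
which acts on each fibre as a nonzero multiple of $\bs$.

The fibres of any perfect complex are modules over the tangent spaces.
Indeed, the derivative $\pr_vd$ of the differential anticommutes with $d$
and so acts on the fibre. Differentiating $d^2=0$ twice shows that these
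operators anticommute with each other. The action is independent of the
choices, and it is compatible with morphisms and with pull-backs.

\begin{propos}\label{fibre}
The fibre $H_b$ is a polarized module over $V=T^{1,0}_bB$, whose Lefschetz
operator is a nonzero multiple of $\bs$. As a module it does not depend on
$\zeta$.
\end{propos}
\proof
Let $\kappa_v$ be the restriction of $\iota_v\Theta$ to $M\times\{b\}$. It
is a $(0,1)$-form with values in $\End E_b$ and represents the
Kodaira--Spencer class of $v$. Up to a common sign, $a_v$ is multiplication
by $\kappa_v$ followed by the harmonic projection. By $SU(2)$-invariance
the mixed component of $\Theta$ is a section of
$\Xi_B\otimes\Xi_M\otimes\End E$. Hence the operators $a_v$ are the same
for all $\zeta$, once we identify $V$ with $\Xi_B^*\otimes\OO(1)_\zeta$.

Complex conjugation followed by $J$ is a quaternionic structure $j_M$ on
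the $(0,1)$-forms at a point of $M$. In an orthonormal basis
$\theta_r,j_M\theta_r$ the form $\bs$ is proportional to
$\sum\theta_r\wedge j_M\theta_r$. Let $L$ be multiplication by this sum.
Then $[L,L^*]=q-n$ on $(0,q)$-forms, and
$[L^*,\theta\wedge]=(j_M\theta\wedge)^*$.

Write $\kappa_v=\sum\theta\otimes\phi$. The curvature is skew-Hermitian and
$J$-invariant. Hence $\sum j_M\theta\otimes\phi^*=\kappa_{jv}$, where
$jv=\pm J\bar v$ with a universal sign. Thus
$[L^*,\kappa_v\wedge]=(\kappa_{jv}\wedge)^*$ on forms. The harmonic
projection commutes with $L$ and $L^*$, so (\ref{pol}) holds on $H_b$ with
the $L^2$-metric. $\blacksquare$

\medskip
The module $H_b$ records only the first derivative of the family. It
nevertheless determines the direct image in a whole neighbourhood of $b$.

\begin{propos}\label{lin}
Near any point $(b,\zeta_0)$ the space $Z(B)$ has holomorphic coordinates
$(z,\zeta)$, with $z\in V$ and $s_b=\{z=0\}$, in which $\K$ is isomorphic
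to the pull-back of $K(H_b)$.
\end{propos}
\proof
Choose a point $\infty\neq\zeta_0$ of $\PP^1$ and put $x=(b,\infty)$. Let
$\eta$ be an affine coordinate vanishing at $\infty$. We also regard $\eta$
as a section of $\OO(1)$. The normal bundle of $s_b$ twisted by
$\OO(-\infty)$ is trivial. By Kodaira's theorem, the sections of $p$ that
pass through $x$ and are close to $s_b$ form a manifold $\Y$ of dimension
$2m$, which we take to be a small ball. For the same reason the evaluation
map $\varphi:\Y\times\PP^1\to Z(B)$ is a local isomorphism at
$(s_b,\zeta_0)$, and the vertical vector
$$
z(y)=\pr_\eta y|_{\eta=0}-\pr_\eta s_b|_{\eta=0}
$$
is a coordinate on $\Y$.

Let $\G$ be a perfect complex on $\Y\times\PP^1$ whose restriction to
$\{s_b\}\times\PP^1$ has cohomology sheaves $H^i\otimes\OO(i)$. We claim
that, after shrinking $\Y$, it is isomorphic to a complex with terms
$H^i\otimes\OO(i)$. If all $H^i$ vanish this is clear. Otherwise let $r$ be
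the top degree. The restriction of $\G$ is the sum of its shifted
cohomology sheaves, so the restriction of $\G(-r)[r]$ has no
hypercohomology in positive degrees. By base change the inclusion of the
top summand extends to a morphism $H^r\otimes\OO(r)[-r]\to\G$. By
induction its cone is a complex $C$ of the required form in degrees less
than $r$. Then $\G$ is the cone of a morphism
$C[-1]\to H^r\otimes\OO(r)[-r]$. This morphism is a map of complexes,
because $\OO(r-i)$ has no higher cohomology on $\Y\times\PP^1$ for $i<r$.
The claim follows.

By (\ref{pure}) the claim applies to $\G=\varphi^*\K$. The differential $d$
of the resulting complex is a matrix of sections of $\OO(1)$. The map
$\varphi$ contracts $\Y\times\{\infty\}$ to $x$, so the fibre has full
dimension along this set and $d$ vanishes there. Thus $d=\eta\,\beta(y)$,
where $\beta$ is a holomorphic matrix on $\Y$. Similarly $d$ vanishes along
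$\{s_b\}\times\PP^1$, that is, $\beta(s_b)=0$.

Along $\Y\times\{\infty\}$ the terms of the complex are identified with
the fixed fibre of $\K$ at $x$. Change the frames over $\Y$ so that this
identification is constant. Then $\beta(y)=\pr_\eta d$ is the action on
that fibre of the tangent vector $\varphi_*\pr_\eta=\pr_\eta y|_{\eta=0}$.
The action is linear in the tangent vector and $\beta(s_b)=0$. Hence
$\beta$ is a linear function of $z$.

Away from $\infty$ we trivialize $\OO(1)$ by $\eta$, and the differential
becomes $\beta(z)$. Being linear, it coincides with its derivative at
$(b,\zeta_0)$, which is the module structure of $H_b$. $\blacksquare$

\medskip
We call these coordinates a {\it linear chart}. Let $V^0_b$ be the space of
vectors acting by zero on $H_b$. By (\ref{pol}) it is $j$-invariant, so its
codimension is an even number $2c(b)$. Put
$$
B_c=\{b\in B:\ c(b)=c\},\qquad Z_c=B_c\times\PP^1 .
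$$
In a linear chart centred over $b$, the fibre of $\K$ at $(z,\zeta)$ is the
module $H_b(z)$. For $z\in V^0_b$ it equals $H_b$. For $z\notin V^0_b$ both
$z$ and $V^0_b$ act on it by zero, so the value of $c$ is smaller than
$c(b)$. Hence $B_0\cup\dots\cup B_c$ is open, and $Z_{c(b)}$ is given in
the chart by $z\in V^0_b$. Thus $Z_c$ is a locally closed complex
submanifold of codimension $2c$, and $B_c$ is a hyperk\"ahler submanifold
with normal spaces $\nu_b=V/V^0_b$. The dimensions of the $H^q(M,E_b)$ are
locally constant on $B_c$.

\begin{deff}
For $b\in B_c$ let $(W_{c,k})_b$ be the image of the multiplication map
\begin{equation}\label{W}
\Lambda^{2c}\nu_b\otimes H^{n+k-c}(M,E_b)\longrightarrow H^{n+k+c}(M,E_b).
\end{equation}
\end{deff}

In particular $W_{0,k}$ is the usual bundle of harmonic $(0,n+k)$-forms
over the open set where the cohomology does not jump. For a holomorphic
bundle $W$ on $B_c$ we denote by $\IC(W)$ the extension of $W[-c]$ to $B$
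by Deligne's formula (\ref{ic}) of Appendix B.

\begin{theorem}\label{th2}
The spaces $(W_{c,k})_b$, with the $L^2$-metric and the $L^2$-connection,
form hyperholomorphic bundles on the $B_c$. For every induced complex
structure the following statements hold.

(i) The complexes $\IC(W_{c,k})$ are perfect, and in the derived category
of $B$
\begin{equation}\label{main}
R\pi_*E\simeq\bigoplus_{c,k}\IC(W_{c,k})[-n-k].
\end{equation}

(ii) Multiplication by $\bs^k$ is an isomorphism $W_{c,-k}\to W_{c,k}$ for
$k\ge 0$.

(iii) For $c'>c$ the fibres of $\IC(W_{c,k})$ at the points of $B_{c'}$ lie
in degrees $|i|<c'$.

(iv) If $B$ is compact, every holomorphic endomorphism of $W_{c,k}$ is
parallel. Hence $R\pi_*E$ is a sum of shifts of complexes $\IC(W)$, where
$W$ is a bundle with irreducible holonomy on a component of a stratum and
$\End\,\IC(W)=\C$.
\end{theorem}

The simplest module with a jump shows why intersection complexes are
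needed. Take $H=\C\oplus V\oplus\C$, the Ext algebra of a stable bundle on
a K3 surface. Then $K(H)$ is the complex $\OO\to V\otimes\OO\to\OO$, the
cone over the monad of a charge one instanton. For $m=1$ it resolves a
skyscraper sheaf. For $m\ge2$ it is indecomposable and has two cohomology
sheaves, a reflexive one and a skyscraper. So $R\pi_*E$ cannot be expected
to be the sum of its cohomology sheaves.

\vspace{5mm}\centerline{\bf Proof of the theorem.}\vspace{5mm}

We work on $Z(B)$ and use the perverse $t$-structure of Appendix B for the
strata $Z_c$. Let $P_k$ be the $k$-th perverse cohomology of $\K$. A priori
it is only a complex of $\OO$-modules.

\begin{lemma}\label{perv}
In a linear chart centred over $b$ we have $P_k\simeq K(G_k)$, where
$G_k=\Gr_k[k]$ is the balanced module obtained from $H_b$ by Theorem
\ref{th1}. Moreover, $L^k:P_{-k}\to P_k(-2k)$ is an isomorphism for
$k\ge0$, and $\K\simeq\oplus_kP_k[-k]$.
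\end{lemma}
\proof
By Proposition \ref{lin} and Theorem \ref{th1}(iii), in the chart
$\K\simeq\oplus K(G_k)[-k]$. Suppose that $(z,\zeta)$ lies in $Z_c$. Then a
subspace of codimension $2c$ acts by zero on $H_b(z)$, and hence on its
summand $G_k(z)$. By Proposition \ref{amp} the fibre of $K(G_k)$ at this
point lies in degrees $|i|\le c$. So $K(G_k)$ is perverse by Lemma
\ref{crit}. This proves the first statement. It also shows that the
perverse truncations of $\K$ induce the filtration $F_k$ on the fibre at
the centre of the chart.

Truncation is functorial. Hence the morphism $L^k:P_{-k}\to P_k(-2k)$ acts
on this fibre as a nonzero multiple of the isomorphism of Theorem
\ref{th1}(i). Every point is the centre of a linear chart. A morphism of
perfect complexes which is an isomorphism on all fibres is an isomorphism.

The global splitting now follows by Deligne's argument \cite{D}. Let $r>0$
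be maximal with $P_{-r}\neq0$. The composition
$$
P_{-r}[r]\to\K\stackrel{L^r}{\longrightarrow}\K(-2r)[2r]\to P_r(-2r)[r]
$$
is an isomorphism. So $P_{-r}[r]\to\K$ has a left inverse and
$\K\to P_r[-r]$ has a right inverse. Therefore
$\K\simeq P_{-r}[r]\oplus\K'\oplus P_r[-r]$, where $\K'$ has perverse
cohomology $P_k$ for $|k|<r$. The component of $L$ on $\K'$ induces the
same maps between these $P_k$ as $L$ does, and induction applies.
$\blacksquare$

\begin{lemma}\label{supp}
There are holomorphic bundles $\W_{c,k}$ on $Z_c$ such that
$P_k\simeq\oplus_c\IC(\W_{c,k})$. For $c'>c$ the fibres of $\IC(\W_{c,k})$
along $Z_{c'}$ lie in degrees $|i|<c'$.
\end{lemma}
\proof
We argue by induction over the open sets $U_c=Z_0\cup\dots\cup Z_c$. Write
$P=P_k$. Since $P$ is perverse and $Z_c$ is closed in $U_c$, there are
canonical morphisms on $U_c$
\begin{equation}\label{int}
\HH^c_{Z_c}(P)[-c]\longrightarrow P\longrightarrow\HH^c(P)|_{Z_c}[-c],
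\end{equation}
where $\HH^c_{Z_c}$ denotes local cohomology.

We compute their composition in a linear chart centred at a point of
$Z_c$. By Proposition \ref{amp} with $z=0$, the module $G_k$ is the sum of
a free module over $\Lambda^*(V/V^0_b)$ and a module $G'$ in degrees
$|i|<c$. The free module gives a Koszul complex. It resolves the bundle
$G_k^c\otimes\OO_{Z_c}$ placed in degree $c$, and for this summand both
maps in (\ref{int}) are isomorphisms. For $K(G')$ both outer terms vanish
by Lemma \ref{crit}.

So the composition (\ref{int}) is an isomorphism, and
$\W_{c,k}:=\HH^c(P)|_{Z_c}$ is a vector bundle on $Z_c$. We get a splitting
$P\simeq\W_{c,k}[-c]\oplus P'$ over all of $U_c$. The fibres of $P'$ along
$Z_c$ lie in degrees $|i|<c$. By Lemma \ref{crit}, $P'$ is the intermediate
extension of $P|_{U_{c-1}}$. Intermediate extension is additive, which
completes the induction. $\blacksquare$

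\medskip
We next identify the bundles $\W_{c,k}$. By the two lemmas, the fibre of
$\K$ at a point of $Z_c$ is the direct sum of the fibres of the $P_k[-k]$,
and these are submodules. On the $k$-th one, $\Lambda^{2c}\nu$ maps degree
$k-c$ isomorphically onto degree $k+c$ and kills all other degrees. So
$\W_{c,k}$ is the image of (\ref{W}). It is a holomorphic subbundle of the
bundle formed over $Z_c$ by the groups $H^{n+k+c}(M,E_b)$.

The harmonic forms make up a smooth bundle over $B_c$, since their
dimension is locally constant. This bundle, its $L^2$-metric and the
connection obtained by projecting that of $E$ are independent of $\zeta$.
For each $\zeta$ the $(0,1)$-part of the connection defines the holomorphic
structure on the cohomology bundle \cite{BGS}. So the connection is
hyperholomorphic, as in \cite{BBH}. By Proposition \ref{fibre} the
subbundle $W_{c,k}$ is also independent of $\zeta$. It is holomorphic for
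two opposite complex structures, and therefore it is parallel. Thus
$W_{c,k}$ is hyperholomorphic, and by (\ref{pure}) the bundle $\W_{c,k}$ is
its pull-back to $Z_c$ twisted by $\OO(k+c)$.

The complexes $\IC(\W_{c,k})$ are summands of the $P_k$, so they are
perfect. Their restrictions to a fibre of $p$ satisfy the same bounds on
degrees. By Lemma \ref{crit} these restrictions are the $\IC(W_{c,k})$.
This proves (i) and (iii). Statement (ii) follows by applying
$\HH^c(\cdot)|_{Z_c}$ to the isomorphism of Lemma \ref{perv}.

Finally, let $B$ be compact. The relative canonical bundle of $\pi$ is
$\OO(-2n)$, so the dual of $\K$ is $R\pi_*\E^*(-n)[n]$. Hence
$R{\cal H}om(\K,\K)$ is the direct image of the bundle $\E^*\boxtimes\E$ on
$Z(M\times M\times B)$, twisted by $(-2n)[2n]$. Apply (\ref{pure}) to the
compact manifold $M\times M\times B$. We find that each
$R^ip_*R{\cal H}om(\K,\K)$ is a sum of copies of $\OO(i)$. The same then
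holds for the summand $R^ip_*R{\cal H}om(P,P)$, where $P=\IC(\W_{c,k})$.

In particular these sheaves commute with base change, and the one with
$i=0$ is trivial. So every endomorphism of $P$ over one fibre of $p$
extends to $Z(B)$. Now a holomorphic endomorphism of $W_{c,k}$ induces an
endomorphism of $\IC(W_{c,k})$, and hence extends to an endomorphism of
$\W_{c,k}$. The extension is constant along the horizontal lines. It is
therefore holomorphic for all complex structures, that is, parallel. To
finish (iv), decompose the unitary connection into irreducible parts and
use that $\IC$ is fully faithful. $\blacksquare$

\medskip
The theorem applies equally to tensor products, duals and compositions of
such direct images. Each of these is again the direct image of a
hyperholomorphic bundle, for a product of compact hyperk\"ahler manifolds.
For the ordinary direct image sheaves it has the following consequence.

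\begin{corol}
Each $R^q\pi_*E$ is the direct sum of its torsion and of a reflexive sheaf,
which is locally free outside a set of complex codimension at least $4$. If
$\dim_{\C}B=2$, then $R\pi_*E$ is a direct sum of shifted vector bundles
and shifted structure sheaves of reduced points.
\end{corol}
\proof
By (\ref{ic}), the zeroth cohomology sheaf of $\IC(W_{0,k})$ is the direct
image of $W_{0,k}$ under the inclusion $B_0\subset B$. It is coherent by
Theorem \ref{th2}. It is reflexive because $B\setminus B_0$ has codimension
at least $2$. All other cohomology sheaves of the summands in (\ref{main})
vanish on $B_0$. By Theorem \ref{th2}(iii), $\IC(W_{0,k})$ is a vector
bundle on $B_0\cup B_1$. If $m=1$, this set is all of $B$, and $B_1$ is
discrete. $\blacksquare$

\medskip
So over a base of real dimension four, the main example in \cite{GK}, the
index bundle always extends across the jumps, and the remaining part of the
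index is a sum of point classes.

A case of special interest is that of a flat hyperk\"ahler torus $T$ of
complex dimension $2n$ and its dual $\widehat T$. The curvature of the
Poincar\'e bundle ${\cal P}$ is a multiple of the natural pairing between
the two tangent spaces, so ${\cal P}$ is hyperholomorphic. The Nahm
transform of a bundle $E_0$ on $T$ is
$\widehat E_0=R\pi_*(E_0\otimes{\cal P})$. By Mukai's theorem \cite{Mu},
which holds for all complex tori \cite{BBP}, it is an equivalence of
derived categories.

\begin{theorem}\label{th3}
Let $E_0$ be a hyperholomorphic bundle on $T$ with irreducible holonomy.
Then
$$
\widehat E_0\simeq\IC(W)[-n]
$$
for a single hyperholomorphic bundle $W$ with irreducible holonomy, defined
on a dense open subset of a translate of a quaternionic subtorus of
$\widehat T$. Moreover:

(i) the set of flat line bundles $\xi$ with
$H^{n+i}(T,E_0\otimes\xi)\neq0$ has codimension at least $2|i|$, and at
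least $2|i|+2$ if $i\ne0$ and $\chi(E_0)\neq0$;

(ii) one has
$$
(-1)^n\int_T ch_{2n}(E_0)\ge0 .
$$
Equality holds exactly when $E_0$ is the tensor product of a flat line
bundle and a holomorphic bundle pulled back from the quotient of $T$ by a
nonzero quaternionic subtorus.
\end{theorem}
\proof
A hyperholomorphic connection is Hermitian Yang--Mills \cite{V1}, so the
holomorphic endomorphisms of $E_0$ are parallel. Hence
$\End\,\widehat E_0=\End\,E_0=\C$. So (\ref{main}) has only one nonzero
term, and its bundle $W=W_{c,k}$ is irreducible and lives on one component
$\Sigma$ of the stratum. By Theorem \ref{th2}(ii) we have $k=0$.

The second fundamental form of $\Sigma$ is complex bilinear for two
anticommuting complex structures, so it vanishes. Thus $\Sigma$ is an open
piece of the image of an affine quaternionic subspace. Its closure is the
support of $\widehat E_0$, an analytic set of the same dimension as
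$\Sigma$. The closure is therefore a translate of a quaternionic subtorus
$\widehat T'$.

Statement (i) follows from Theorem \ref{th2}(iii), since
$\chi(E_0)\neq0$ forces $c=0$. If $c=0$, then
$\int ch_{2n}(E_0)=\chi(E_0)=(-1)^n\,{\rm rk}\,W$, and the inequality in
(ii) is strict. If $c>0$, then $\chi(E_0)=0$. In this case (\ref{ic})
exhibits $\IC(W)$ as the direct image of a coherent complex on the
translate of $\widehat T'$. The inverse transform of such a complex is a
flat line bundle tensored with a pull-back from the torus dual to
$\widehat T'$ \cite{Mu}. That torus is the quotient of $T$ by a nonzero
quaternionic subtorus. Conversely, every such pull-back has $ch_{2n}=0$.
$\blacksquare$

\medskip
The proof of the first assertion uses only that the transform is fully
faithful. So any fully faithful transform with a hyperholomorphic kernel
takes irreducible bundles to single intersection complexes. For $n=1$,
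Theorem \ref{th3} says that the transform of an irreducible instanton on
$T^4$ is a vector bundle, unless the instanton is a flat line bundle and
the transform is a point. This is the form in which the Nahm transform
appears in the physical literature \cite{Sch,BB}.

\head{Appendix A: Limits of Hermitian metrics.}

The following lemma is an elementary substitute for the norm estimates of
\cite{CKS}. Let $(\,,)_s$ be a Hermitian metric on a finite dimensional
graded space $H$, with orthogonal graded pieces, which depends rationally
on a small $s>0$. Define $Y$ by $s\pr_s(x,y)_s=-(Yx,y)_s$. Norms of
operators are taken in the metric $(\,,)_s$.

\begin{lemma}\label{lim}
Suppose that $Y$ is bounded as $s\to0$. Then the subspaces
$F_k=\{x:(x,x)_s=O(s^{-k})\}$ form a finite filtration by graded subspaces,
and $\Gr=\oplus F_k/F_{k-1}$ carries a Hermitian metric with the following
properties.

(i) Every bounded rational family of operators on $H$ has a limit in
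$\End\,\Gr$. The limit is compatible with sums, products, adjoints and
norms.

(ii) If $A$ is constant and $s^dA$ is bounded, then $AF_k\subset F_{k+2d}$,
and the limit of $s^dA$ is the induced map $\Gr_k\to\Gr_{k+2d}$.

(iii) If $\Gamma$ acts as $k$ on $\Gr_k$, then the limit of $Y$ is
$\frac12(\Gamma+\Gamma^*)$.
\end{lemma}
\proof
Put $s=u^2$. The Gram--Schmidt process turns a constant homogeneous basis
into an orthonormal basis $f_1,\dots,f_l$, which is meromorphic at $u=0$.
The lattice $\LL$ it spans over $\C\{u\}$ consists of the meromorphic germs
of bounded norm. We give $\LL/u\LL$ the metric in which the $f_i$ are
orthonormal. A bounded family of operators has a holomorphic matrix in this
basis, and its value at $u=0$ is the limit. This gives (i) for the space
$\LL/u\LL$.

Let $C$ be the matrix of $u\pr_u$ in the basis $f_i$. It is triangular with
real diagonal. Differentiating $(f_i,f_j)_s=\delta_{ij}$ gives
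$C+C^*=2Y$. Hence $C$ is bounded, and $u\pr_u$ preserves $\LL$.

The lattice contains all germs that vanish to a sufficiently high order.
Applying polynomials in $u\pr_u$, we see that together with
$\sum x_ku^k$ it contains each term $x_ku^k$. So $\LL$ consists of the
germs with $x_k\in F_k$ for all $k$. This identifies $\LL/u\LL$ with $\Gr$
and proves (ii). Under this identification $C(0)=\Gamma$, which proves
(iii). $\blacksquare$

\head{Appendix B: Perverse sheaves of $\OO$-modules.}

Let $X$ be a complex manifold, partitioned into finitely many locally
closed submanifolds $X_c$ of codimension $2c$, $0\le c\le m$. Assume that
the sets $U_c=X_0\cup\dots\cup X_c$ are open, and let
$j_c:U_{c-1}\to U_c$ be the inclusions. The construction of
\cite[\S\S1.4, 2.1]{BBD} applies to any ringed space with a finite
stratification. We use it for the derived category of all $\OO_X$-modules,
with the perversity equal to $c$ on $X_c$. It gives a $t$-structure, whose
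truncations commute with restriction to open sets and with twists by line
bundles. A complex $P$ lies in its heart, and is called {\it perverse}, if
for all $c$
\begin{equation}\label{pervcond}
\HH^i(P)|_{X_c}=0\quad(i>c),\qquad \HH^i_{X_c}(P)=0\quad(i<c).
\end{equation}

A perverse complex on $U_{c-1}$ has a unique extension to $U_c$ for which
both conditions on $X_c$ hold also for $i=c$. This {\it intermediate
extension} is given by the additive and fully faithful functor
$\tau_{\le c-1}Rj_{c*}$. If $W$ is a holomorphic bundle on $X_c$, regarded
as a sheaf on $U_c$, then $W[-c]$ is perverse, and we put
\begin{equation}\label{ic}
\IC(W)=\tau_{\le m-1}Rj_{m*}\cdots\tau_{\le c}Rj_{c+1\,*}\big(W[-c]\big).
\end{equation}
For a general $W$ this complex need not have coherent cohomology. For the
bundles of Theorem \ref{th2} coherence is part of the statement.

\begin{lemma}\label{crit}
Let $P$ be a perfect complex. If its fibres along $X_c$ lie in degrees
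$|i|\le c$, then (\ref{pervcond}) holds on $X_c$. If they lie in degrees
$|i|<c$, then both conditions hold also for $i=c$.
\end{lemma}
\proof
Near a point of $X_c$, represent $P$ by a complex of free modules whose
differential vanishes at that point. Its terms lie in the same degrees as
the fibre, which gives the statements on $\HH^i(P)$. The statements on
local cohomology follow because $\HH^i_{X_c}(\OO_X)=0$ for $i<2c$.
$\blacksquare$

\begin{thebibliography}{99}

\bibitem{AHL} O.~Amini, J.~Huh, M.~Larson, {\it A decomposition theorem for
Lefschetz modules}, preprint (2025).

\bibitem{AB} D.~Arinkin, R.~Bezrukavnikov, {\it Perverse coherent sheaves},
Moscow Math. J. 10 (2010).

\bibitem{ADHM} M.~Atiyah, V.~Drinfeld, N.~Hitchin, Yu.~Manin,
{\it Construction of instantons}, Phys. Lett. A 65 (1978).

\bibitem{BBH} C.~Bartocci, U.~Bruzzo, D.~Hern\'andez Ruip\'erez,
{\it A hyperk\"ahler Fourier transform}, Diff. Geom. Appl. 8 (1998).

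\bibitem{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, {\it Faisceaux
pervers}, Ast\'erisque 100 (1982).

\bibitem{BBP} O.~Ben-Bassat, J.~Block, T.~Pantev, {\it Non-commutative tori
and Fourier--Mukai duality}, Compositio Math. 143 (2007).

\bibitem{BGS} J.-M.~Bismut, H.~Gillet, C.~Soul\'e, {\it Analytic torsion
and holomorphic determinant bundles III}, Comm. Math. Phys. 115 (1988).

\bibitem{BB} P.~Braam, P.~van Baal, {\it Nahm's transformation for
instantons}, Comm. Math. Phys. 122 (1989).

\bibitem{BW} N.~Budur, B.~Wang, {\it Cohomology jump loci of differential
graded Lie algebras}, Compositio Math. 151 (2015).

\bibitem{CKS} E.~Cattani, A.~Kaplan, W.~Schmid, {\it Degeneration of Hodge
structures}, Ann. of Math. 123 (1986).

\bibitem{CM} M.~de Cataldo, L.~Migliorini, {\it The Hodge theory of
algebraic maps}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).

\bibitem{D} P.~Deligne, {\it Th\'eor\`eme de Lefschetz et crit\`eres de
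d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES 35 (1968).

\bibitem{GK} A.~Gerasimov, A.~Kotov, {\it Transgression on hyperk\"ahler
manifolds and generalized higher torsion forms}, arXiv:math/0012248.

\bibitem{GL} M.~Green, R.~Lazarsfeld, {\it Higher obstructions to deforming
cohomology groups of line bundles}, J. Amer. Math. Soc. 4 (1991).

\bibitem{HKLR} N.~Hitchin, A.~Karlhede, U.~Lindstr\"om, M.~Ro\v cek,
{\it Hyperk\"ahler metrics and supersymmetry}, Comm. Math. Phys. 108
(1987).

\bibitem{Mu} S.~Mukai, {\it Duality between $D(X)$ and $D(\hat X)$ with its
application to Picard sheaves}, Nagoya Math. J. 81 (1981).

\bibitem{Sch} H.~Schenk, {\it On a generalised Fourier transform of
instantons over flat tori}, Comm. Math. Phys. 116 (1988).

\bibitem{Sn} C.~Schnell, {\it Holonomic $D$-modules on abelian varieties},
Publ. Math. IH\'ES 121 (2015).

\bibitem{Si} C.~Simpson, {\it Mixed twistor structures},
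arXiv:alg-geom/9705006.

\bibitem{V1} M.~Verbitsky, {\it Hyperholomorphic bundles over a
hyperk\"ahler manifold}, J. Algebraic Geom. 5 (1996),
arXiv:alg-geom/9307008.

\bibitem{V2} M.~Verbitsky, {\it Coherent sheaves on general K3 surfaces and
tori}, Pure Appl. Math. Q. 4 (2008).

\bibitem{V3} M.~Verbitsky, {\it Positive forms on hyperk\"ahler manifolds},
Osaka J. Math. 47 (2010), arXiv:0801.1899.

\bibitem{V4} M.~Verbitsky, {\it Desingularization of singular hyperk\"ahler
varieties I}, Math. Res. Lett. 4 (1997).

\end{thebibliography}

\end{document}
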